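\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{df}{Definition}[section]
\newtheorem{lm}[df]{Lemma}
\newtheorem{pr}[df]{Proposition}
\newtheorem{Th}[df]{Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\su}{\overline{s}}
\newcommand{\sd}{\underline{s}}

\title{Aubry sets of positive measure for smooth twist maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the size of the Aubry set for the basic example of discrete weak KAM theory, the Frenkel-Kontorova cost on the circle. When an irrational rotation number has no invariant curve, its Aubry-Mather set is a Cantor set, which has been expected to have zero Lebesgue measure. We show that this fails for $C^\infty$ potentials: for every irrational rotation number, the measure can be any number between $0$ and $1$. For Diophantine rotation numbers, the Mather measure can moreover be made absolutely continuous, or else hyperbolic. In particular, MacKay's theorem that uniformly hyperbolic cantori have dimension zero does not extend to non-uniformly hyperbolic ones.
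\end{abstract}

\section*{Introduction}

Discrete weak KAM theory associates with a continuous cost a critical constant, critical sub-solutions and an Aubry set (\cite{BB}, \cite{Za}). Zavidovique proved in \cite{Za} that sub-solutions can be made strict away from the Aubry set, and that a non isolated point $x$ lies in the projected Aubry set exactly when the Ma\~n\'e potential $\varphi(x,\cdot)$ is continuous at $x$. All obstructions are thus carried by this set, and one would like to know how large it can be. We address this question for twist maps, the example from which the theory grew.

Let $\T=\R/\Z$ and $V\in C^\infty(\T,\R)$. We consider the twist map and the costs
$$f_V(x,v)=\big(x+v+V'(x),\,v+V'(x)\big),$$
$$c_a(x,y)=\min_{k\in\Z}\tfrac12(y+k-x-a)^2+V(x),\qquad a\in\R.$$
A real sequence $(x_j)$ is a \emph{minimal configuration} if each of its finite pieces minimizes $\sum \frac12(x_{j+1}-x_j)^2+V(x_j)$ with fixed end points. For $\rho$ irrational, the recurrent minimal configurations of rotation number $\rho$ are the sequences $x_j=h(\theta+j\rho\pm0)$. Here the \emph{hull function} $h$ is increasing, satisfies $h(\theta+1)=h(\theta)+1$, and is unique up to a translation of the variable (\cite{AL}, \cite{M1}, \cite{Ba}). We denote by $K_\rho\subset\T$ the closure of its range. The corresponding orbits of $f_V$ carry a unique invariant probability, the Mather measure, which projects onto $h_*\Leb$. If $h$ is continuous, these orbits form an invariant curve. Otherwise $K_\rho$ is a Cantor set, called a cantorus, and $\Leb(K_\rho)$ is the mass of the continuous part of $dh$.

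In Aubry's description of the pinned phase of the Frenkel-Kontorova model (\cite{Au}, \cite{AL}), a discontinuous hull function is the sum of its jumps, so that $\Leb(K_\rho)=0$. This is a theorem for uniformly hyperbolic cantori, which even have dimension zero (MacKay \cite{Mk}, see also Fathi \cite{Fa}). In low regularity it can fail, since Herman's formula (\cite{He}, see Lemma \ref{herman}) turns any $C^1$ Denjoy example into a $C^1$ twist map. To our knowledge, the smooth case has remained undecided. Our main result settles it:

\begin{Th}\label{main}
Let $\rho$ be irrational and $0<\lambda<1$. There is $V\in C^\infty(\T,\R)$ such that:
\begin{enumerate}
\item[(1)] $K_\rho$ is a Cantor set of Lebesgue measure $\lambda$;
\item[(2)] $K_\rho$ is the projected Aubry set of $c_a$ for some $a\in\R$;
\item[(3)] $f_V$ has no essential invariant curve.
\end{enumerate}
\end{Th}

By \cite{Za}, the points $x$ at which $\varphi(x,\cdot)$ is continuous then form a nowhere dense set of measure $\lambda$. The next theorem shows that the dynamics on such a set can be of two opposite kinds:

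\begin{Th}\label{dioph}
If $\rho$ is Diophantine, the potential of Theorem \ref{main} can be chosen to have either one of the following additional properties:
\begin{enumerate}
\item[(a)] the projected Mather measure is equivalent to the restriction of Lebesgue measure to $K_\rho$;
\item[(b)] the Mather measure has a positive Lyapunov exponent.
\end{enumerate}
\end{Th}

In case (a), $h$ is discontinuous although its derivative is positive almost everywhere. Our potentials are not claimed to be small, and the real analytic case, which includes the standard map, is not settled here.

The closest earlier constructions concern irregular invariant curves: those of Herman \cite{He} in class $C^{3-\e}$, of Arnaud \cite{Ar} in class $C^2$, of Avila and Fayad \cite{AF} in class $C^1$, and recently of Wang \cite{Wa} in class $C^\infty$. From this line of work we borrow Herman's formula, and the idea of perturbing inside a wandering interval. The description of positive Jacobi operators by conductances, which we use throughout, is classical.

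In the first part, we recognize Aubry sets by means of an explicit sub-solution. The second part reduces both theorems to a linear problem. We look for a potential whose second derivative is locally constant on $K_\rho$ away from two points, so that $dh$ solves a linear Jacobi equation over the rotation. The jumps of $V''$ must then be smoothed out inside the gaps. This is possible if the Jacobi operator is extremely close to being singular at those gaps. The last two parts construct such operators.

\section{On critical sub-solutions}

We recall the definitions of \cite{Za} for a continuous cost $c$ on $\T$. A function $u$ is an $\alpha$-sub-solution if $u(y)-u(x)\leqslant c(x,y)+\alpha$ for all $x,y$. It is critical if $\alpha$ is the least constant $\alpha[0]$ for which sub-solutions exist. A sequence is calibrated by $u$ if equality holds for all its consecutive pairs. A point is in the projected Aubry set if every critical sub-solution calibrates a bi-infinite sequence through it. By \cite[Section 1]{Za}, it is enough to test continuous sub-solutions.

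Let $g:\R\to\R$ lift an orientation preserving circle homeomorphism, and let $V_g$ be a primitive of $g+g^{-1}-2\Id$. We set
$$a=\int_0^1(t-g^{-1}(t))\,dt,\qquad u(x)=\int_0^x(t-g^{-1}(t)-a)\,dt,$$
$$\Lambda(x,y)=\int_{g(x)}^y(g^{-1}(t)-x)\,dt.$$
The function $u$ is periodic. The function $\Lambda$ is non negative and vanishes only for $y=g(x)$. The following is a variational form of Herman's formula.

\begin{lm}\label{herman}
The function $V_g$ is periodic, and there is a constant $\alpha$ such that
\begin{equation}\label{fenchel}
\tfrac12(y-x-a)^2+V_g(x)+\alpha=u(y)-u(x)+\Lambda(x,y).
\end{equation}
\end{lm}

\begin{proof}
We have $\Lambda(x,y)=G(x)+G^*(y)-xy$, where $G$ is a primitive of $g$ and $G^*$ is its Legendre transform. Hence $\partial_x\Lambda=g(x)-y$ and $\partial_y\Lambda=g^{-1}(y)-x$, and both sides of \eqref{fenchel} have the same partial derivatives. Periodicity follows from $\Lambda(x+1,y+1)=\Lambda(x,y)$.
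\end{proof}

\begin{pr}\label{aubry}
Let $K\subset\T$ be a minimal invariant set of $g$. Let $V\geqslant V_g$ be continuous and periodic, with $V=V_g$ on $K$. Assume that every orbit of $g$ outside $K$ meets $\{V>V_g\}$. Then the orbits of $g$ in $K$ are minimal configurations for $V$, and $K$ is the projected Aubry set of $c_a$.
\end{pr}

\begin{proof}
Replacing $V_g$ by $V$ in \eqref{fenchel} adds $(V-V_g)(x)$ to the right hand side. Both this term and $\Lambda$ are non negative and vanish along orbits in $K$. Summing along a chain proves that these orbits are minimal.

The same identity shows that $u$ is an $\alpha$-sub-solution for $c_a$, whose bi-infinite calibrated sequences are exactly the orbits in $K$. Sub-solutions are bounded, so summing their defining inequality along such an orbit gives $\alpha=\alpha[0]$. The projected Aubry set is therefore contained in $K$. If $w$ is a continuous critical sub-solution, then $w-u$ is non increasing along orbits in $K$. It is constant on $K$ by minimality, so $w$ calibrates these orbits as well.
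\end{proof}

\section{From Jacobi fields to smooth potentials}

From now on $\rho$ is a fixed irrational number. Let $\Omega$ be the Cantor set obtained from $\T$ by splitting each point $j\rho$, $j\in\Z$, into a left copy $z_j^-$ and a right copy $z_j^+$. We call $j$ the \emph{index} of these points. The rotation lifts to a minimal and uniquely ergodic homeomorphism $\sigma$ of $\Omega$, whose invariant probability is denoted by $d\theta$. An \emph{arc} is a closed and open set $[z_i^+,z_j^-]$, and a \emph{step function} is a locally constant function. A function $F$ \emph{jumps at} $j$ if $F(z_j^-)\neq F(z_j^+)$.

The \emph{Jacobi equation} with coefficient $W:\Omega\to\R$ is
$$y(\sigma z)+y(\sigma^{-1}z)=W(z)y(z).$$
We consider it on $\Omega$, on an orbit, or at the interior points of an orbit segment. Its elementary properties are collected in the appendix (Lemma \ref{jacobi}).

\begin{df}\label{adm}\rm
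A pair $(W,S)$ is \emph{admissible} if:
\begin{enumerate}
\item $W:\Omega\to\R$ is continuous, and locally constant outside $\{z_0^-,z_0^+\}$;
\item $S\subset\Z$ contains $0$ and all the jumps of $W$, is unbounded above and below, and $s\rho\to0$ in $\T$ as $|s|\to\infty$ in $S$;
\item there are positive sequences $\xi^-,\xi^+$ such that $\xi^\pm_{j+1}+\xi^\pm_{j-1}=W(z_j^\pm)\xi^\pm_j$ for all $j\in\Z$.
\end{enumerate}
\end{df}

Let $(W,S)$ be admissible. For $j\notin S$ we write $W_{[j]}=W(z_j^\pm)$. For $s\in S$, let $\sd<s<\su$ be its neighbours in $S$. By Lemma \ref{jacobi} there is a unique sequence $e^s$ such that
$$e^s_s=1,\qquad e^s=0\ \text{ on }S\setminus\{s\},\qquad e^s_{j+1}+e^s_{j-1}=W_{[j]}e^s_j\ \text{ for }j\notin S.$$
It is positive for $\sd<j<\su$ and zero elsewhere. We set
$$\gamma_s=e^s_{s+1}+e^s_{s-1},\qquad \kappa_s^\pm=W(z_s^\pm)-\gamma_s,\qquad \om_s=\max\{\kappa^\pm_{\sd},\kappa^\pm_s,\kappa^\pm_{\su}\}.$$
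These numbers measure how far the Jacobi operator on $(\sd,\su)$ is from being singular.

By the same lemma, $e^{\su}_{s+1}=e^s_{\su-1}$; we call this positive number $\beta_s$. Let $\varrho_s^\pm=\xi^\pm_{\su}/\xi_s^\pm$. Since $\xi^\pm=\sum_s\xi^\pm_se^s$, the equation at $s$ reads
\begin{equation}\label{kappa}
\kappa_s^\pm=\beta_s\varrho_s^\pm+\beta_{\sd}/\varrho^\pm_{\sd}.
\end{equation}
In particular $\kappa_s^\pm>0$ and $\beta_s^2\leqslant\kappa_s^+\kappa^+_{\su}$, so that $\beta_s,\beta_{\sd}\leqslant\om_s$.

We can now state the reduction to a linear problem.

\begin{Th}\label{crit}
Let $(W,S)$ be admissible, and assume the following.
\begin{enumerate}
\item[(H1)] There is a probability $\nu$ on $\Omega$, without atoms, such that for all Borel sets $E$
\begin{equation}\label{eigen}
\nu(\sigma E)+\nu(\sigma^{-1}E)=\int_EW\,d\nu.
\end{equation}
\item[(H2)] There are numbers $\ell_s>0$, $s\in S$, such that $\sum_s\ell_s\|e^s\|_{1}<\infty$, and $\om_s=O(\ell_s^k)$ for every $k$.
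\end{enumerate}
Then for every $\lambda\in(0,1)$ there is a smooth $V$ satisfying the conclusions of Theorem \ref{main}. Moreover, the hull function induces a homeomorphism $h:\Omega\to K_\rho$ such that
$$\Leb|_{K_\rho}=\lambda\,h_*\nu,\qquad 2+V''\circ h=W.$$
\end{Th}

\begin{proof}
\emph{The Cantor set.} Extend $\ell$ to $\Z$ by $\ell_j=\sum_s\ell_se^s_j$. Multiplying by a constant, which does not affect (H2), we may assume that $\sum_j\ell_j=1-\lambda$. Regard $\nu$ as a measure on $\T$, and let $h:\R\to\R$ be a distribution function of the periodic lift of
$$\lambda\nu+\sum_j\ell_j\delta_{j\rho}.$$
It is strictly increasing, and $h(\theta+1)=h(\theta)+1$. The closure $K\subset\T$ of its range is a Cantor set, with gaps $J_j=(h(j\rho-0),h(j\rho+0))$ of length $\ell_j$. The function $h$ induces a homeomorphism $\Omega\to K$, and $\Leb|_K=\lambda h_*\nu$. We define $g$ on the lift of $K$ by $g(h(\theta\pm0))=h(\theta+\rho\pm0)$.

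\medskip
\emph{Filling the gaps.} For $s\in S$ we choose an increasing piecewise affine homeomorphism $G_s:[0,\ell_s]\to[0,\ell_{\su}]$. It has slope $\varrho_s^-$ near the left end and $\varrho_s^+$ near the right end, and satisfies:
\begin{itemize}
\item $G_s'\leqslant\varrho_s^-$ on the first eighth of its domain, and $G_s'\leqslant\varrho_s^+$ on the last eighth;
\item $(G_s^{-1})'\leqslant1/\varrho_s^-$ on the first eighth of its domain, and $(G_s^{-1})'\leqslant1/\varrho_s^+$ on the last eighth;
\item its only other slope lies between $\ell_{\su}/(2\ell_s)$ and $2\ell_{\su}/\ell_s$.
\end{itemize}
To obtain it, rescale the rectangle $[0,\ell_s]\times[0,\ell_{\su}]$ to the unit square. Follow the prescribed slope from $(0,0)$ until leaving $[0,\frac14]^2$, do the same backwards from $(1,1)$ in $[\frac34,1]^2$, and join the two points reached. The middle slope is in $[\frac12,2]$. If the rescaled initial slope is at most $2$, the first piece covers $[0,\frac18]$. Otherwise it exceeds the middle slope. This gives the first inequality, and the other three follow by symmetry.

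Define increasing piecewise affine homeomorphisms $h_j:[0,1]\to[0,\ell_j]$ by
$$h_0(t)=\ell_0t,\qquad h_{\su}=G_s\circ h_s\ \ (s\in S),\qquad h_j=\sum_se^s_jh_s\ \ (j\in\Z).$$
Identifying each gap with $(0,\ell_j)$ by a translation, we set $g=h_{j+1}\circ h_j^{-1}$ on $J_j$. Then $g$ lifts a circle homeomorphism with minimal set $K$, and every orbit outside $K$ meets $J_0$.

Let us compute the Stieltjes measure $E\mapsto\Leb(gE)+\Leb(g^{-1}E)$ of $g+g^{-1}$. On $K$ it has density $W\circ h^{-1}$, by \eqref{eigen}. On $J_j$ with $j\notin S$ it has density $W_{[j]}$, because $h_{j+1}+h_{j-1}=W_{[j]}h_j$. For $s\in S$ we have
$$h_{s+1}+h_{s-1}=\gamma_sh_s+\beta_sh_{\su}+\beta_{\sd}h_{\sd},$$
so the density on $J_s$ is $\gamma_s+\phi_s$, where
$$\phi_s=\beta_sG_s'+\beta_{\sd}(G_{\sd}^{-1})'.$$
By \eqref{kappa}, $\phi_s\leqslant\kappa_s^-$ on the first eighth of $J_s$ and $\phi_s\leqslant\kappa_s^+$ on the last eighth, with equality near the end points. Since all lengths are at most $1$, on the whole gap
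$$0\leqslant\phi_s\leqslant\kappa_s^-+\kappa_s^++2(\beta_s+\beta_{\sd})/\ell_s\leqslant6\om_s/\ell_s.$$
Thus $V_g$ is $C^{1,1}$, and $2+V_g''$ is the density just described.

\medskip
\emph{Smoothing from above.} Fix $s\in S$ and write $\ell=\ell_s$, $\om=\om_s$. Let $F_s$ be the function on $[0,\ell]$ with $F_s''=\phi_s$ and $F_s(0)=F_s'(0)=0$. Then $0\leqslant F_s\leqslant3\om\ell$ and $0\leqslant F_s'\leqslant6\om$. Let $P^-$ and $P^+$ be the quadratic polynomials which agree with $F_s$ near $0$ and near $\ell$. The bounds on $\phi_s$ give $F_s\leqslant P^-$ on the first eighth and $F_s\leqslant P^+$ on the last eighth.

Choose once and for all a smooth $\eta:\R\to[0,1]$, equal to $1$ near $0$ and to $0$ on $[\frac18,\infty)$. With $\eta^-(x)=\eta(x/\ell)$ and $\eta^+(x)=\eta(1-x/\ell)$, set
$$\widetilde F_s=\eta^-P^-+\eta^+P^++(1-\eta^--\eta^+)\,3\om\ell.$$
This function is smooth, it is at least $F_s$, and it equals $F_s$ near both ends. As polynomials in $x/\ell$, the $P^\pm$ have coefficients of size $O(\om\ell)$. Therefore
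\begin{equation}\label{deriv}
|\widetilde F_s^{(k)}|\leqslant A_k\,\om_s\ell_s^{1-k}
\end{equation}
with $A_k$ independent of $s$.

Let $V_0$ be equal to $V_g+\widetilde F_s-F_s$ on each $J_s$, $s\in S$, and to $V_g$ elsewhere. The corrections have disjoint supports and uniformly bounded second derivatives, so $V_0$ is $C^{1,1}$. Almost everywhere $2+V_0''=\Phi$, where
$$\Phi=W\circ h^{-1}\text{ on }K,\qquad \Phi=W_{[j]}\text{ on }J_j\ (j\notin S),\qquad \Phi=\gamma_s+\widetilde F_s''\text{ on }J_s\ (s\in S).$$

We claim that $\Phi$ is smooth. Let $Z_s$ be $\widetilde F_s'''$ on $J_s$ and $0$ elsewhere. It is smooth, and by \eqref{deriv} and (H2) the series $Z=\sum_sZ_s$ converges in every $C^k$ norm. Near the two ends of $J_s$, the function $\Phi$ equals $W(z_s^-)$ and $W(z_s^+)$ respectively. A closed interval disjoint from $\overline{J_0}$ meets finitely many $J_s$, $s\in S$, and $\Phi$ is constant between them. Hence $\Phi'=Z$ except perhaps at the two end points of $J_0$. At these points $\Phi$ is continuous, because $W$ is continuous and the oscillation of $\Phi$ on $J_s$ tends to $0$. So $\Phi'=Z$ everywhere, and $V_0$ is smooth.

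\medskip
\emph{Conclusion.} Let $\zeta$ be smooth, positive on $J_0$ and zero elsewhere. Take $V=V_0+t\zeta$, with $t>0$ so large that $V''<-2$ somewhere. Proposition \ref{aubry} applies. The orbits of $g$ in $K$ are recurrent minimal configurations of rotation number $\rho$, so $K=K_\rho$ and $h$ is the hull function. This proves (1), (2) and the last assertion of the theorem.

For (3) we use the criterion of \cite{M2}. By Birkhoff's theorem, an essential invariant curve is a graph. It induces an increasing homeomorphism $g_1$ with $g_1+g_1^{-1}=2\Id+V'$, which forces $V''\geqslant-2$.
\end{proof}

\section{Construction for every rotation number}

We obtain $W$ as a limit of coefficients which have an explicit positive solution. At each step the coefficient is changed only on a small arc around $0$.

Suppose we are given decreasing arcs $T_n$, $n\geqslant n_0$, with intersection $\{z_0^-,z_0^+\}$; we allow $T_{n_0}=\Omega$. Suppose also that we are given step functions
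$$m_n:T_n\to(0,1],\qquad m_n=1\text{ on }T_{n+1}.$$
We define by induction positive step functions $\psi_n$, equal to $1$ on $T_n$, starting with $\psi_{n_0}=1$. In the applications, $m_n$ and $T_{n+1}$ are chosen after $\psi_n$.

Given $\psi_n$, let
$$W_n=(\psi_n\circ\sigma+\psi_n\circ\sigma^{-1})/\psi_n.$$
For $z\in T_n$, let $r_n(z)$ be the first return time to $T_n$ and $R_nz$ the point of return. We call the orbit segment from $z$ to $R_nz$ an \emph{$n$-link}. Its \emph{conductance} $C_n(z)$ is defined by
$$\frac1{C_n(z)}=\sum_{k=0}^{r_n(z)-1}\frac1{\psi_n(\sigma^kz)\psi_n(\sigma^{k+1}z)}.$$
By Lemma \ref{jacobi}, the solutions on this link of the Jacobi equation with coefficient $W_n$ are
\begin{equation}\label{interp}
y(\sigma^iz)=\psi_n(\sigma^iz)\big[(1-t_i)\,y(z)+t_i\,y(R_nz)\big],
\end{equation}
where $t_i\in[0,1]$ is $C_n(z)$ times the sum of the first $i$ terms above. In particular,
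\begin{equation}\label{flux}
y(\sigma z)-\psi_n(\sigma z)y(z)=C_n(z)\big(y(R_nz)-y(z)\big),
\end{equation}
and a symmetric formula holds at the other end. If $y$ is such a solution on the two links meeting at $z\in T_n$, we get
\begin{equation}\label{reduce}
y(\sigma z)+y(\sigma^{-1}z)-W_n(z)y(z)=\Delta_ny(z),
\end{equation}
where
$$\Delta_ny(z)=C_n(z)\big(y(R_nz)-y(z)\big)+C_n(R_n^{-1}z)\big(y(R_n^{-1}z)-y(z)\big).$$

We define $\psi_{n+1}$ to be $m_n$ on $T_n$, extended along the $n$-links by \eqref{interp}. Then $0<\psi_{n+1}\leqslant\psi_n\leqslant1$, and so $C_n\leqslant1$. The difference $U_n=W_{n+1}-W_n$ vanishes outside $T_n$, and
\begin{equation}\label{U}
U_nm_n=\Delta_nm_n\quad\text{on }T_n.
\end{equation}
If an $(n+1)$-link visits $T_n$ at the successive points $w_0,\dots,w_{L+1}$, Lemma \ref{jacobi}(ii) gives
\begin{equation}\label{series}
\frac1{C_{n+1}(w_0)}=\sum_{i=0}^L\frac1{C_n(w_i)\,m_n(w_i)\,m_n(w_{i+1})}.
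\end{equation}
Finally, with $\|\cdot\|$ the uniform norm, we set
$$\e_n=2\|C_n\|+\sum_{k\geqslant n}\|U_k\|.$$

\begin{pr}\label{limit}
Assume that the $\e_n$ are finite. Then $W_n$ converges uniformly to a continuous function $W$, equal to $W_n$ outside $T_n$. Moreover:
\begin{enumerate}
\item[(i)] The function $\psi=\lim\psi_n$ solves the Jacobi equation with coefficient $W$, and it is positive on the orbits of $z_0^\pm$. Thus conditions 1 and 3 of Definition \ref{adm} hold.
\item[(ii)] Some probability $\nu$ satisfies \eqref{eigen}. If $\nu$ has an atom, the Jacobi equation has a positive summable solution on the orbit of $z_0^-$ or of $z_0^+$.
\item[(iii)] If $(W,S)$ is admissible and the points $z^\pm_{\sd},z^\pm_s,z^\pm_{\su}$ lie in $T_n$, then $\kappa_s^\pm\leqslant\e_n$.
\end{enumerate}
\end{pr}

\begin{proof}
The convergence is clear, and the equation for $\psi_n$ passes to the limit. A non negative solution which vanishes at one point vanishes on the whole orbit. Since $\psi(z_0^\pm)=1$, this proves (i).

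For (ii), any weak limit of the probabilities proportional to $\psi_nd\theta$ satisfies \eqref{eigen}. If $\nu$ has an atom, $y(z)=\nu(\{z\})$ is a positive summable solution on its orbit. It attains its maximum on a finite set. By \eqref{interp} and $\psi_n\leqslant1$, this set meets every $T_n$. Hence it contains $z_0^-$ or $z_0^+$.

For (iii), let $z=z_s^\pm$. The two $n$-links meeting at $z$ have their indices in $[\sd,\su]$, and $W=W_n$ at their interior points. As $e^s\geqslant0$ and $e^s_s=1$, formula \eqref{reduce} gives $\gamma_s\geqslant W_n(z)-2\|C_n\|$. Therefore $\kappa_s^\pm\leqslant W(z)-W_n(z)+2\|C_n\|\leqslant\e_n$.
\end{proof}

We now use the continued fraction of $\rho$. The denominators $q_n$, the errors $\theta_n=q_n\rho-p_n$ and the arcs $I_n$ between $0$ and $\theta_n$ are recalled in the appendix.

\begin{proof}[Proof of Theorem \ref{main}]
Take $n_0=1$ and $T_n=I_n\cup I_{n+1}$, and set $D_n=T_n\setminus T_{n+1}\subset I_n$.

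\medskip
\emph{The induction.} We assume that $\psi_n$ is constant on each floor of the two towers over $I_n$ and $I_{n+1}$. Then $C_n$ has a constant value $\Gamma_n$ on $I_{n+1}$ and a constant value $\Gamma_n'$ on $I_n$. We also assume that $\Gamma'_n\leqslant\Gamma_n$. Both assumptions hold for $n=1$. Let
$$\tau_n=(n+4)\Gamma_n,$$
and let $m_n$ be the solution of
$$m_n=1\text{ on }T_{n+1},\qquad \Delta_nm_n=\tau_nm_n\text{ on }D_n.$$
Along each $(n+1)$-link this is a finite linear system. By the maximum principle it has a unique solution, with values in $(0,1]$. The system is the same for all starting points in $I_{n+1}$, while the links starting in $I_{n+2}$ do not visit $D_n$. Hence $\psi_{n+1}$ is constant on the floors of the next two towers, and $\Gamma_{n+1}=\Gamma_n'$.

Any non negative solution of $\Delta_ny=\tau_ny$ at a point $w\in D_n$ satisfies
\begin{equation}\label{decay}
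y(w)\leqslant\frac{y(R_nw)+y(R_n^{-1}w)}{n+4}.
\end{equation}
So $m_n\leqslant2/(n+4)$ on $D_n$. The last term of \eqref{series} then gives
$$\Gamma'_{n+1}\leqslant\frac{2\,\Gamma_n'}{n+4}\leqslant\Gamma_{n+1},$$
which completes the induction. It follows that $\Gamma_n'\leqslant2^n/n!$. By \eqref{U} we have $U_n=\tau_n$ on $D_n$ and $|U_n|\leqslant2\Gamma_n$ on $T_{n+1}$. Hence $\e_n$ decreases faster than any exponential, and Proposition \ref{limit} applies.

\medskip
\emph{The set $S$.} We have $W=2$ outside $T_1$. On $D_n$,
$$W=\psi_n\circ\sigma+\psi_n\circ\sigma^{-1}+\tau_n.$$
The first term is constant on $I_n$. The second is constant on each of $R_nI_n$ and $R_nI_{n+1}$, and these two arcs meet at the index $q_n+q_{n+1}$. The end points of $D_n$ have indices $q_n$ and $q_{n+2}$. Therefore $(W,S)$ is admissible for
$$S=\{0\}\cup\{-q_n,\ q_n,\ q_n+q_{n+1}\ :\ n\geqslant1\}.$$

\medskip
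\emph{Verification of (H2).} Let $M_n$ be the largest sum of $\psi_n$ over an $n$-link, end points included. Consider an orbit segment with end points in $T_n$, whose interior avoids $T_{n+1}$. Let $y$ be the solution on it with coefficient $W_{n+1}$ and with value $1$ at both ends. We claim that
\begin{equation}\label{mass}
\sum y\leqslant4M_n.
\end{equation}
By \eqref{reduce}, inequality \eqref{decay} holds at each interior visit to $T_n$. The sum $Y$ of the values of $y$ at these visits thus satisfies $Y\leqslant(2+2Y)/5$, so $Y\leqslant1$. By \eqref{interp}, $\sum y\leqslant M_n(2+2Y)$, which proves the claim.

Applied to $\psi_{n+1}$, inequality \eqref{mass} gives $M_{n+1}\leqslant4M_n$. Now let $s,\su$ be consecutive elements of $S$, of the same sign, with absolute values in $[q_{n+1},q_{n+2}]$. Follow the orbit of the copy of $0$ which lies in $I_n$. Its point of index $q_{n+1}$ is in $I_{n+1}$. The points $-\theta_{n+1}$, $\pm\theta_{n+2}$ and $\theta_n+\theta_{n+1}$ are interior to $T_n$. So the points of index $s$ and $\su$ lie in $T_n$. The points in between avoid $T_{n+1}$, by the best approximation property. Hence \eqref{mass} applies to $e^s+e^{\su}$ on $[s,\su]$.

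Set $\ell_0=1$, and $\ell_s=5^{-n}$ when $q_n\leqslant|s|<q_{n+1}$. There are at most three such $s$ for each $n$, and we have just seen that $\|e^s\|_1=O(4^n)$ for them. So $\sum\ell_s\|e^s\|_1<\infty$.

If $s\in S$ and $|s|\geqslant q_{n+1}$, then $|s\rho|_{\T}<|\theta_n|$, so both $z_s^\pm$ lie in $T_{n-1}$. Proposition \ref{limit}(iii) therefore gives $\om_s\leqslant\e_{n-4}$ when $q_n\leqslant|s|<q_{n+1}$ and $n\geqslant5$. This is $O(\ell_s^k)$ for every $k$.

\medskip
\emph{Verification of (H1).} Let $y$ be a positive solution on the orbit of $z\in\{z_0^-,z_0^+\}$. For all $n$ of one parity we have $z\in I_{n+1}$, and then $w=R_nz=\sigma^{q_n}z$ lies in $D_n$. The equation $\Delta_ny(w)=\tau_ny(w)$ gives
$$(\tau_n+\Gamma_n+\Gamma_n')\,y(w)\geqslant\Gamma_n\,y(z),\qquad\text{so}\qquad y(\sigma^{q_n}z)\geqslant\frac{y(z)}{n+6}.$$
Thus $y$ is not summable, and the measure $\nu$ of Proposition \ref{limit}(ii) has no atom. Theorem \ref{crit} concludes the proof.
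\end{proof}

\section{Absolutely continuous and hyperbolic examples}

In this section $\rho$ is Diophantine. We keep the notation of the previous section, with $n_0=0$ and $T_0=\Omega$. We use integers $N_n$ with $N_{n+1}=N_n^B$, where $B\geqslant2$ depends only on $\rho$ and $N_0$ is large. For both examples, hypothesis (H2) will come from the following lemma.

\begin{lm}\label{poly}
Assume that:
\begin{enumerate}
\item[(P1)] the end points of $T_n$ and the jumps of $\psi_n$ have indices of absolute value less than $N_n$, and $r_n\leqslant N_n$;
\item[(P2)] $\e_n=O(N_n^{-k})$ for every $k$.
\end{enumerate}
Then there is a set $S$ such that $(W,S)$ is admissible and satisfies (H2).
\end{lm}

\begin{proof}
For $|j|>N_n$, the points $z_j^\pm$ are both inside or both outside $T_n$, and $W_n$ does not jump at $j$. Let $k_n^+$ be the least $j>N_n$, and $k_n^-$ the greatest $j<-N_n$, such that $z_j^\pm\in T_n$. Then $|k_n^\pm|\leqslant2N_n$. Say that $j$ has \emph{rank} $n$ if
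$$j\in[k^-_{n+1},k_n^-)\cup(k_n^+,k_{n+1}^+]\quad\text{and}\quad z_j^\pm\in T_n.$$
Let $S$ consist of the integers of $[k_0^-,k_0^+]$ and of those which have a rank. Since $W=W_n$ outside $T_n$, the set $S$ contains all the jumps of $W$, and the pair is admissible.

Two consecutive elements of $S$ in $[k_n^+,k_{n+1}^+]$, or in $[k_{n+1}^-,k_n^-]$, bound an $n$-link. On it $e^s+e^{\su}=\psi_n\leqslant1$. So $\|e^s\|_1\leqslant2N_{n+1}$ for $s$ of rank $n$, and there are at most $4N_{n+1}$ such $s$. Take $\ell_s=N_{n+1}^{-3}$ for these, and $\ell_s=1$ on $[k_0^-,k_0^+]$. Then $\sum\ell_s\|e^s\|_1<\infty$.

Every rank occurs on both sides of $0$. Proposition \ref{limit}(iii) therefore gives $\om_s\leqslant\e_{n-2}$ for $s$ of rank $n\geqslant2$. By (P2) this is $O(\ell_s^k)$ for every $k$.
\end{proof}

Let $A$ be the constant of Lemma \ref{arith}. For a large integer $X$, an \emph{$X$-arc around} $\theta$ is an arc whose end points lie on either side of $\theta$, at distances between $1/X$ and $2/X$, and have indices of absolute value at most $X^A$. By Lemma \ref{arith} such arcs exist, and any $X^A$ consecutive points of an orbit meet them. Also, if $X$ is a high enough power of $N$, all return times to an $X$-arc exceed any prescribed power of $N$.

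In both constructions below we write $N=N_n$. All new arcs will be $X$-arcs with $X\leqslant N^{O(1)}$, where the exponents depend only on $\rho$. The value $\psi_{n+1}(z)$ will depend only on the values of $\psi_n$, and of the indicator functions of $T_n$ and of the new arcs, at the points $\sigma^iz$ with $|i|\leqslant N^{O(1)}$. So the jumps of $\psi_{n+1}$ have indices at most $N^{O(1)}$ in absolute value. Consequently (P1) propagates from $n$ to $n+1$, provided $B$ is large enough.

\begin{proof}[Proof of Theorem \ref{dioph}(a)]
We make $\psi_{n+1}$ very small on a tiny part of each $(n+1)$-link, and equal to $\psi_n$ elsewhere.

Choose $j_0\in[4N^2,5N^2]$ with $z_{j_0}^\pm\in T_n$. Let $X\geqslant12N^3$ be a power of $N$ such that the closed intervals of radius $2/X$ around the points $j\rho$, $|j|\leqslant7N^2$, are pairwise disjoint. Let $D$ be an $X$-arc around $j_0\rho$. The arcs $\sigma^iD$, $|i|\leqslant2N^2$, are pairwise disjoint. Each of them lies inside or outside $T_n$, and at distance more than $2/X$ from $0$. In particular $D\subset T_n$, and the sets $R_n^iD$, $|i|\leqslant N$, are disjoint translates of $D$. Define
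$$m_n=2^{|i|-N}\ \text{ on }R_n^iD\ \ (|i|\leqslant N),\qquad m_n=1\ \text{ on the rest of }T_n.$$
Let $T_{n+1}$ be a $Y$-arc around $0$, where $Y\geqslant X$ is a power of $N$ so large that $r_{n+1}>X^A$. Then $T_{n+1}\subset T_n$, and $m_n=1$ on $T_{n+1}$.

The ratio $m_n\circ R_n/m_n$ lies in $[\frac12,2]$, so $\|U_n\|\leqslant2\|C_n\|$ by \eqref{U}. Every $(n+1)$-link visits $D$, so \eqref{series} gives
$$\|C_{n+1}\|\leqslant2^{1-2N_n}\|C_n\|.$$
This proves (P2), and Lemma \ref{poly} gives (H2).

The functions $\psi_{n+1}$ and $\psi_n$ agree outside $\bigcup_{|i|\leqslant N^2}\sigma^iD$, a set of measure at most $12N^2/X\leqslant1/N_n$. As $\sum1/N_n<1$, the limit $\psi$ equals $1$ on a set of positive measure. The set $\{\psi>0\}$ is invariant, so it has full measure. Hence
$$\nu=\frac{\psi\,d\theta}{\int\psi\,d\theta}$$
satisfies (H1) and is equivalent to $d\theta$. Theorem \ref{crit} gives a potential for which $\Leb|_{K_\rho}=\lambda h_*\nu$. This measure is equivalent to the projected Mather measure $h_*d\theta$.
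\end{proof}

\begin{proof}[Proof of Theorem \ref{dioph}(b)]
This time $\psi_{n+1}$ will be small on most of each link.

Let $T_{n+1}\subset T_n$ be an $X$-arc around $0$, where $X$ is a power of $N$ so large that $r_{n+1}\geqslant N^3$. Set
$$\tau_0=e^2,\qquad \tau_n=e^{-N_{n-1}}\quad(n\geqslant1).$$
On an $(n+1)$-link whose successive visits to $T_n$ are $w_0,\dots,w_{L+1}$, define $m_n$ by
$$m_n(w_0)=m_n(w_1)=m_n(w_{L+1})=1,$$
$$\Delta_nm_n(w_i)=\tau_nm_n(w_i)\qquad(2\leqslant i\leqslant L).$$
By the maximum principle, $m_n$ is well defined and takes values in $(0,1]$. By \eqref{U}, $\|U_n\|\leqslant\max(\tau_n,2\|C_n\|)$.

\medskip
\emph{The conductances are exponentially small.} Let $y$ be the solution with coefficient $W_{n+1}$ on the segment from $w_1$ to $w_{L+1}$, with $y(w_1)=0$ and $y(w_{L+1})=1$. By Lemma \ref{jacobi}(i) and (ii), $1/y(\sigma w_1)$ is the sum of the terms with $i\geqslant1$ in \eqref{series}. Together with \eqref{flux}, this gives
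$$C_{n+1}(w_0)\leqslant y(\sigma w_1)=C_n(w_1)\,y(w_2)\leqslant y(w_2).$$
We have $\Delta_ny(w_i)=\tau_ny(w_i)\geqslant0$ for $2\leqslant i\leqslant L$. So the numbers $C_n(w_i)(y(w_{i+1})-y(w_i))$ are non negative, and for $i\geqslant2$ they are at least $\tau_ny(w_i)$. Hence $y(w_i)\leqslant C_n(w_i)y(w_{i+1})/\tau_n$, and
$$C_{n+1}(w_0)\leqslant\prod_{i=2}^L\frac{C_n(w_i)}{\tau_n}.$$

Let $\chi_n$ be the largest number such that $C_n\leqslant e^{-\chi_nr_n}$ on $T_n$. The two $n$-links omitted from the product have total length at most $2N_n\leqslant2N_n^{-2}r_{n+1}(w_0)$. For $n=0$ each factor equals $e^{-2}$, so $\chi_1\geqslant2(1-2N_0^{-2})$. For $n\geqslant1$ we have $r_n\geqslant N_{n-1}^3$, so as long as $\chi_n\geqslant1$,
$$\chi_{n+1}\geqslant(\chi_n-N_{n-1}^{-2})(1-2N_n^{-2}).$$
If $N_0$ is large, it follows by induction that
\begin{equation}\label{expo}
C_n\leqslant e^{-r_n}\quad\text{on }T_n,\text{ for all }n\geqslant1.
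\end{equation}
This implies (P2), and Lemma \ref{poly} gives (H2).

\medskip
\emph{There is no atom.} Let $y$ be a positive solution with coefficient $W$ on the orbit of $z\in\{z_0^-,z_0^+\}$. Apply \eqref{interp} to the $(n+1)$-link starting at $z$. Since $m_n(z)=m_n(R_nz)=1$, we obtain
$$y(R_nz)\geqslant\Big(1-\frac{C_{n+1}(z)}{C_n(z)}\Big)\,y(z).$$
The ratios $C_{n+1}(z)/C_n(z)$ lie in $(0,1)$, and their product is $0$. So the sum over $n$ of the right hand sides diverges. The points $R_nz$ are distinct, so $y$ is not summable. By Proposition \ref{limit}(ii), hypothesis (H1) holds, and Theorem \ref{crit} provides the potential $V$.

\medskip
\emph{The exponent.} Since $2+V''\circ h=W$, the derivative of $f_V$ along the cantorus is linearly conjugate to the cocycle
$$z\mapsto\begin{pmatrix}W(z)&-1\\1&0\end{pmatrix}$$
over $\sigma$. For $z\in T_n$, the solution with $y(z)=0$ and $y(\sigma z)=1$ satisfies $y(R_nz)=1/C_n(z)\geqslant e^{r_n(z)}$, by \eqref{flux} and \eqref{expo}. For a continuous cocycle $\mathcal A$ over a uniquely ergodic homeomorphism, the quantity $\limsup_{r}\frac1r\max_z\log\|\mathcal A_r(z)\|$ is at most the top Lyapunov exponent (\cite{Fu}). As $r_n\to\infty$, that exponent is at least $1$.
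\end{proof}

\appendix

\section{Appendix: Jacobi equations and rotations}

We gather here the elementary facts used above.

\begin{lm}\label{jacobi}
Assume that the equation $y_{i+1}+y_{i-1}=w_iy_i$, $0<i<r$, has a positive solution $\psi_0,\dots,\psi_r$. Let
$$\Sigma_i=\sum_{k=0}^{i-1}\frac1{\psi_k\psi_{k+1}},\qquad t_i=\frac{\Sigma_i}{\Sigma_r}.$$
For given $y_0$ and $y_r$ there is a unique solution, namely
$$y_i=\psi_i\Big((1-t_i)\frac{y_0}{\psi_0}+t_i\frac{y_r}{\psi_r}\Big).$$
Moreover:
\begin{enumerate}
\item[(i)] the value at $1$ of the solution with boundary data $(0,1)$, and the value at $r-1$ of the solution with boundary data $(1,0)$, are both equal to $(\psi_0\psi_r\Sigma_r)^{-1}$;
\item[(ii)] the number $\psi_0\psi_r\Sigma_r$ does not depend on the positive solution $\psi$.
\end{enumerate}
\end{lm}

\begin{proof}
A sequence $y$ is a solution if and only if $\psi_i\psi_{i+1}(y_{i+1}/\psi_{i+1}-y_i/\psi_i)$ is independent of $i$. This gives the formula. Point (i) follows by substitution, and (ii) follows from (i).
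\end{proof}

Let $p_n/q_n$ be the convergents of $\rho$, with $q_0=1$ and $q_{n+1}=a_{n+1}q_n+q_{n-1}$. Let $\theta_n=q_n\rho-p_n$, and let $|\cdot|_{\T}$ be the distance to $\Z$. For $n\geqslant1$, let $I_n\subset\Omega$ be the arc between $0$ and $\theta_n$. The following facts are classical (see \cite[Chapter I]{MS}).
\begin{enumerate}
\item The $\theta_n$ alternate in sign and decrease in absolute value, and $|\theta_n|<1/q_{n+1}$.
\item (Best approximation.) If $0<|j|<q_{n+1}$ and $|j|\neq q_n$, then $|j\rho|_{\T}>|\theta_n|$.
\item The first return time to $I_n\cup I_{n+1}$ is $q_{n+1}$ on $I_n$ and $q_n$ on $I_{n+1}$. The floors $\sigma^iI_n$, $0\leqslant i<q_{n+1}$, and $\sigma^iI_{n+1}$, $0\leqslant i<q_n$, form a partition of $\Omega$.
\item If $R_n$ is this first return map, $I_n\setminus I_{n+2}$ is the disjoint union of the arcs $R_n^iI_{n+1}$, $1\leqslant i\leqslant a_{n+2}$. The arcs $R_n^{a_{n+2}+1}I_{n+1}$ and $R_nI_{n+2}$ lie in $I_{n+1}\cup I_{n+2}$.
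\end{enumerate}

Recall that $\rho$ is Diophantine if $|j\rho|_{\T}\geqslant\gamma|j|^{-\tau}$ for some $\gamma,\tau>0$ and all $j\neq0$.

\begin{lm}\label{arith}
If $\rho$ is Diophantine, there is an integer $A$ such that, for every integer $X\geqslant2$:
\begin{enumerate}
\item[(i)] $|j\rho|_{\T}\geqslant X^{-A}$ for $0<|j|\leqslant X$;
\item[(ii)] any $X^A$ consecutive points of an orbit of the rotation meet every open interval of length $1/X$.
\end{enumerate}
\end{lm}

\begin{proof}
Point (i) restates the definition. For (ii), let $q_n$ be the first denominator which is at least $4X$. Then $q_n<1/|\theta_{n-1}|\leqslant\gamma^{-1}(4X)^\tau$. Any $q_n$ consecutive points of an orbit are within $1/q_n$ of the respective points of a translate of $\frac1{q_n}\Z/\Z$. They therefore meet every open interval of length greater than $3/q_n$.
\end{proof}

\end{document}
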